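# A nonlinear Kalman–Bucy theorem: detectability characterizes uniform exponential stability of the optimal filter

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a diffusion with Lipschitz drift and additive noise, observed in white noise through a Lipschitz function. We prove that the optimal filter is uniformly exponentially stable if and only if the noise-free system satisfies a deterministic detectability inequality. For linear models this inequality is classical detectability. No ergodicity, convexity, small noise or invertibility of the observation function is assumed. Under detectability the filter forgets every prior in total variation, and does so exponentially fast if the prior has a moment of some positive order. Stability persists when the data come from a wrong model. We also prove, without detectability, that the filter is stable whenever some estimator has tight error.

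## 1. Introduction

Consider a signal $X$ in $\mathbb R^d$ and a vector observation $Y$:
$$dX_t=b(X_t)\,dt+\sigma\,dW_t,\qquad dY_t=h(X_t)\,dt+dB_t,\qquad Y_0=0. \tag{1}$$
Here $W,B$ are independent standard Brownian motions.

**Standing assumption.** We have $b(x)=Fx+\sigma g(x)$, the matrix pair $(F,\sigma)$ is controllable, and $g,h$ are globally Lipschitz. When $\sigma$ is invertible, this says only that $b$ and $h$ are Lipschitz.

Let $P^\mu$ be the law of (1) with $X_0\sim\mu$, and let $\mathcal Y_t=\sigma(Y_s:s\le t)$. The filter is $\pi^\mu_t=P^\mu(X_t\in\cdot\mid\mathcal Y_t)$, taken in its weakly right-continuous version. A superscript $x$ stands for $\delta_x$, and $\hat X^x_t$ is the mean of $\pi^x_t$. All the $P^\mu$ are equivalent on $\sigma(Y)$ (Lemma 5), so almost sure statements about filters do not depend on the true prior. We write $\|\alpha\|=|\alpha|(\mathbb R^d)$ for total variation and $\mathcal W_p$ for Wasserstein distance.

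The filter stability problem asks when, and how fast, $\pi^\mu_t$ forgets $\mu$.

### 1.1 Previous results

*Linear models.* For Gaussian priors the sharp condition is detectability [KB, Wo]. Ocone and Pardoux [OP] proved weak stability for non-Gaussian priors. Nguyen and Park [NP] recently obtained the Kalman–Bucy exponential rate in total variation, $\mathcal W_2$ and $\chi^p$, under a tail condition on the prior. They point to nonlinear $b,h$ as a setting where understanding remains very limited.

*Nonlinear models, without rates.* Van Handel proved stability for ergodic signals [vH2]. He proved weak stability under uniform observability [vH3], which he verified for nonlinear diffusions with a class of bi-Lipschitz maps $h$. Characterizations by detectability are known on finite state spaces [vH1, M]. Extending detectability to general models is posed as a problem in [vH3, Remark 3.8].

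*Nonlinear models, with rates.* Exponential rates are known in three situations:

- The state space is compact, or the signal is sufficiently recurrent [AZ, KV, DFMP].
- The model has a convexity structure [St, Wh].
- Time is discrete, and $h(x)$ determines $x$ up to a bounded error [BO, DGLM].

The state-space application in the recent perturbation theory [DG] also requires bi-Lipschitz observations. For (1) with $d=1$, bounded drift and linear $h\neq0$, Bui and Rubenthaler [BR] obtained a polynomial rate.

I know of no earlier characterization of exponential stability for nonlinear diffusions on $\mathbb R^d$.

### 1.2 New results

Let $\varphi_t$ be the flow of $\dot x=b(x)$, and put
$$\delta_t(x,z)=\Big(\int_0^t|h(\varphi_sx)-h(\varphi_sz)|^2\,ds\Big)^{1/2}.$$

**Definition.** The pair $(b,h)$ is *detectable* if there are $T>0$, $\theta\in(0,1)$ and $C<\infty$ such that
$$|\varphi_Tx-\varphi_Tz|\le\theta|x-z|+C\,\delta_T(x,z)+C\qquad\text{for all }x,z\in\mathbb R^d. \tag{D}$$

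So two distant trajectories must either approach each other or produce different outputs. This is a large-scale form of the incremental detectability of Sontag and Wang [SW]. Because of the additive constant, it imposes nothing at bounded distances.

**Theorem 1.** *The following are equivalent.*

**(a)** *$(b,h)$ is detectable.*

**(b)** *There are $C,\lambda,t_1>0$ such that, for all $x,z$ and $t\ge t_1$,*
$$E^x\big[\|\pi^x_t-\pi^z_t\|+\mathcal W_1(\pi^x_t,\pi^z_t)\big]\le Ce^{-\lambda t}|x-z|.$$

**(c)** *There are $C,\lambda,t_1>0$ such that, for all $x,z$ and $t\ge t_1$,*
$$E^x|\hat X^z_t-X_t|^2\le Ce^{-\lambda t}|x-z|^2+C.$$

**(d)** *There are $T>0$, $\theta\in(0,1)$ and $C$ such that $E^x|\hat X^x_T-\hat X^z_T|\le\theta|x-z|+C$ for all $x,z$.*

**Theorem 2 (arbitrary priors).** *Let $(b,h)$ be detectable.*

1. *For all priors $\mu,\nu$, we have $\|\pi^\mu_t-\pi^\nu_t\|\to0$ a.s.*
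2. *For each $p>0$ there is $\lambda_p>0$ such that $\|\pi^\mu_t-\pi^\nu_t\|=O(e^{-\lambda_pt})$ a.s. whenever $\mu,\nu$ have finite $p$-th moments. If $p\ge1$, the same holds for $\mathcal W_p(\pi^\mu_t,\pi^\nu_t)$.*
3. *If in addition $d\mu/d\nu\in L^{r'}(\nu)$ and $1\le r<r'<\infty$, then $\|d\pi^\mu_t/d\pi^\nu_t-1\|_{L^r(\pi^\nu_t)}\to0$ exponentially fast a.s.*

Next, suppose the filter is still computed from (1), but the data have law $\mathbb P$ given by
$$dX_t=(b(X_t)+\sigma u^1_t)\,dt+\sigma\,dW_t,\qquad dY_t=(h(X_t)+u^2_t)\,dt+dB_t,\qquad X_0=x. \tag{2}$$
Here $u=(u^1,u^2)$ is progressively measurable and $|u_t|\le\beta$. The bound $\beta$ need not be small.

**Theorem 3 (wrong model).** *Let $(b,h)$ be detectable.*

1. *There are $C,\lambda,t_1>0$, depending only on the model (1) and $\beta$, such that for $t\ge t_1$ and all $\mu,\nu$ supported in $\{z:|z-x|\le R\}$,*
$$\mathbb E\big[\|\pi^\mu_t-\pi^\nu_t\|+\mathcal W_1(\pi^\mu_t,\pi^\nu_t)\big]\le Ce^{-\lambda t}(1+R),\qquad \mathbb E\,\pi^\nu_t(|\cdot-X_t|^2)\le Ce^{-\lambda t}R^2+C.$$
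2. *Suppose $u_t=u(X_t)$, where $u$ is $L$-Lipschitz and $|u|\le\varepsilon\le\frac12$. Let $\tilde\pi^x_t$ be the optimal filter of the true model (2). Then, with $C$ depending only on the model (1) and $L$,*
$$\sup_{t\ge0}\mathbb E\|\pi^x_t-\tilde\pi^x_t\|\le C\varepsilon\sqrt{\log(1/\varepsilon)}.$$

The last result needs only the standing assumption. It covers positive recurrent signals and detectable models at once.

**Theorem 4 (tracking implies forgetting).** *Suppose there are times $t_j\to\infty$ and $\mathcal Y_{t_j}$-measurable estimators $\hat x_j$ such that $(X_{t_j}-\hat x_j)_j$ is tight under $P^{\mu_0}$ for some prior $\mu_0$. Then $\|\pi^\mu_t-\pi^\nu_t\|\to0$ a.s. for all priors $\mu,\nu$.*

### 1.3 Examples and scope

**Linear models.** Let $b(x)=Fx$ and $h(x)=Hx$. Then (D) is classical detectability. Indeed, if $F-LH$ is Hurwitz, Duhamel's formula for $\dot e=(F-LH)e+L(He)$ gives (D). Conversely, (D) and scaling show that $e^{FT}$ is a strict contraction on the unobservable subspace.

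**Bounded perturbations.** Adding bounded Lipschitz functions to $g$ and $h$ changes $\varphi_T$ and $\delta_T$ by bounded amounts, so it preserves (D). The theorems therefore cover arbitrarily large perturbations of this kind of the models in [NP]. In particular, the filter of [BR] is exponentially stable.

**A Lyapunov criterion.** By Gronwall's lemma, (D) holds if for some positive definite $S$ and some $c>0$,
$$\langle S(x-z),b(x)-b(z)\rangle\le-c|x-z|^2+C|h(x)-h(z)|^2+C.$$
When $h(x)=Hx$, Young's inequality and the Lipschitz bound show that it suffices to check this for $x-z\in\ker H$.

For example, take $dX^1=X^2dt$ and $dX^2=g(X)dt+dW$, with only the position $X^1$ observed. Every Lipschitz force $g$ is allowed: use $S=\begin{pmatrix}K^2+1&-K\\-K&1\end{pmatrix}$ with $K>\mathrm{Lip}(g)$.

**The ground state is not enough.** In [NP], linear detectability is related to the ground state of $\mathcal L^*-\frac12|h|^2$, where $\mathcal L$ is the signal generator. No condition on this operator alone can characterize nonlinear stability.

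To see this, take $d=1$, $\sigma=1$ and $b(x)=x$. The choices $h(x)=x$ and $h(x)=|x|$ give the same operator, and the first is detectable. For the second, $\pi_t^{-1}$ is the mirror image of $\pi_t^{1}$. Hence $E^1[\pi^1_t(\mathbb R_+)-\pi^{-1}_t(\mathbb R_+)]=E^1\operatorname{sgn}X_t$, which has a positive limit.

**The moment condition in Theorem 2 is sharp.** Take $d=1$, $\sigma=1$, $b(x)=-x$ and $h=0$. If $\|\pi^\mu_t-\pi^0_t\|=O(e^{-\lambda t})$, then $\mu(|x|>te^t)\le2P^\mu(|X_t|>t)=O(e^{-\lambda t})$. So $\mu$ has a moment of positive order.

**Limitations.** The rates are not optimized, and in the linear case [NP] gives an explicit rate for its class of priors. Necessity concerns the uniform stability in Theorem 1. Total variation convergence alone can occur without (D), as it does for unobserved Brownian motion.

### 1.4 Method

Detectability bounds the total squared error of a posterior path after time $k$ by its squared error at time $k$, plus noise. A hole-filling iteration turns this into Gaussian localization of the posterior around the true signal. Two posterior paths then stay close on average, and exchanging their pasts gives forgetting.

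Several ingredients come from elsewhere: coupling by change of measure [ATW] (see also [vH1, §7]), the use of tests to control posteriors [Sc], hole filling [Wi], and doubling of variables [KV, DFMP]. A deterministic counterpart of the localization step is the stability theory of full information estimation [AR].

## 2. One-step estimates

Iterating (D), and using Gronwall's lemma on the last incomplete interval, gives $t_0,C_0>0$ such that
$$|\varphi_\tau x-\varphi_\tau z|\le\tfrac14|x-z|+C_0(\delta_\tau(x,z)+1)\qquad\text{for }\tau\in[t_0,2t_0]. \tag{3}$$
Fix such a $\tau$, and write $\varphi=\varphi_\tau$ and $\delta=\delta_\tau$. Lemmas 5, 6 and 9 do not use (3) and hold for any $t_0>0$.

Constants $c,C>0$ may change from line to line. They depend only on the dimensions, $F,\sigma,t_0,C_0$, the Lipschitz constants, and $p,\beta$ where these occur. They never depend on $\tau$, the initial points or the time horizon. A variable $S$ is *sub-Gaussian* if $Ee^{cS^2}\le C$. By Gronwall's lemma,
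$$N:=\sup_{s\le\tau}|X_s-\varphi_sX_0|\le C\sup_{s\le\tau}|W_s|\quad\text{is sub-Gaussian under every }P^x. \tag{4}$$

Let $Q^x$ be the law of $(X_\tau,Y_{[0,\tau]})$ under $P^x$. Let $\mathsf m$ be the law of $X_\tau$ under $P^0$, and let $\mathsf w$ be Wiener measure on observation paths over $[0,\tau]$. Inside $E^x$, functions of $(v,y)$ are evaluated at $(X_\tau,Y_{[0,\tau]})$.

**Lemma 5 (Harnack inequality).**

**(a)** *All the $P^\mu$ are equivalent on $\sigma(X_t:t\ge t_0)\vee\sigma(Y)$.*

**(b)** *$Q^x$ has a density $q_x(v,y)=e^{\psi_x(v,y)}$ with respect to $\mathsf m\otimes\mathsf w$, with $x\mapsto\psi_x(v,y)$ finite and continuous for every $(v,y)$. Moreover,*
$$E^xe^{s(\psi_z-\psi_x)}\le e^{Cs^2|z-x|^2}\qquad\text{for }|s|\ge1. \tag{5}$$

**(c)** *There is a constant $A\ge1$ such that the nonnegative functions*
$$\eta_x=\sup_z\big(|\psi_z-\psi_x|-A|z-x|^2\big),\qquad\bar\eta_x=\sup_{|z-x|\le1}\eta_z$$
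*satisfy $E^xe^{8\bar\eta_x}\le C$.*

*Proof.* By controllability there are bounded matrix functions $\ell,\kappa$, vanishing after $t_0$, with $\ell$ continuous, $\dot\ell=F\ell+\sigma\kappa$ and $\ell_0=I$. Under $P^x$, put $X'_s=X_s+\ell_s(z-x)$ and
$$f^1_s=g(X_s)-g(X'_s)+\kappa_s(z-x),\qquad f^2_s=h(X_s)-h(X'_s).$$
Then $X'_0=z$ and
$$dX'=b(X')ds+\sigma(dW+f^1ds),\qquad dY=h(X')ds+(dB+f^2ds).$$
The process $f=(f^1,f^2)$ vanishes after $t_0$, and $|f|\le C|z-x|$. Let
$$\Lambda=\exp\Big(-\int f\cdot d(W,B)-\tfrac12\int|f|^2ds\Big).$$
By Girsanov's theorem, $(X',Y)$ has law $P^z$ under $\Lambda P^x$. Since $X'=X$ from time $t_0$ on, (a) follows for point masses, and hence for their mixtures.

Also $dQ^z/dQ^x$ is a conditional expectation of $\Lambda$, so Jensen's inequality gives (5). Positive densities exist because $Q^0\sim\mathsf m\otimes\mathsf w$ by the Cameron–Martin theorem.

By (5) and Cauchy–Schwarz, every function $G\ge0$ of $(v,y)$ satisfies
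$$E^xG\le e^{C|w-x|^2}(E^wG^2)^{1/2}. \tag{6}$$
Let $w\neq w'$ lie within distance $R$ of $x$. Apply (6), and then (5) with $s=\pm2Rr/|w-w'|$ for $r\ge1$. This shows that $|\psi_w-\psi_{w'}|/|w-w'|$ is sub-Gaussian under $Q^x$, with constants depending also on $R$.

Kolmogorov's theorem under $Q^0$ now gives a continuous version of $\psi$. By Dudley's inequality [Ve, Theorem 8.1.6], a continuous field on a unit ball with sub-Gaussian difference quotients has sub-Gaussian oscillation. So $\omega_x=\sup_{|z-x|\le1}|\psi_z-\psi_x|$ is sub-Gaussian under $Q^x$.

For (c), let $\mathcal N=d^{-1/2}\mathbb Z^d$. Given $|z-x|\le1$ and any $z'$, choose $w\in\mathcal N$ with $|z'-w|\le1$. Then
$$|\psi_{z'}-\psi_z|-A|z'-z|^2\le\omega_x+\omega_w+|\psi_w-\psi_x|-A\big(\tfrac12|w-x|^2-4\big).$$
By Hölder's inequality, (5) and (6),
$$E^xe^{8(\omega_x+\omega_w+|\psi_w-\psi_x|)}\le Ce^{C|w-x|^2},$$
where $C$ does not depend on $A$. Take $A$ large and sum over $w\in\mathcal N$. ∎

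Let $p_x(y)=\int q_x(v,y)\,\mathsf m(dv)$ be the density of the observations.

**Lemma 6.** $\int\sqrt{p_xp_z}\,d\mathsf w\le Ce^{-c\,\delta(x,z)^2}$.

*Proof.* We may assume $\delta=\delta(x,z)>0$. Put $k_s=(h(\varphi_sz)-h(\varphi_sx))/\delta$ and
$$S=\int_0^\tau k_s\cdot(dY_s-h(\varphi_sx)\,ds).$$
The function $k$ has unit $L^2$ norm. By (4), $S$ is sub-Gaussian under $P^x$, and $S-\delta$ is sub-Gaussian under $P^z$. Thus $P^x(S>\delta/2)$ and $P^z(S\le\delta/2)$ are at most $Ce^{-c\delta^2}$. Split the integral over these two events and use Cauchy–Schwarz. ∎

Think of $x$ as the true initial state and $(x',y)$ as the true outcome of one step. Define the unnormalized filter kernel
$$K(z,dv)=\frac{q_z(v,y)}{p_x(y)}\,\mathsf m(dv).$$

**Lemma 7.** *Assume (3). There are a constant $a\in(0,1]$ and a measurable function $\xi=\xi(x,x',y)\ge1$ with $E^xe^{c\xi}\le C$ such that, for $Q^x$-a.e. $(x',y)$ and all $z$,*
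$$\int K(z,dv)\,e^{a(|v-x'|^2+\eta_z(v,y))}\le e^{\frac a2|z-x|^2+\xi}, \tag{7}$$
$$\int K(z,dv)\,e^{-A|v-x'|^2}\ge e^{-A|z-x|^2-\xi}. \tag{8}$$

*Proof.* **Lower bound.** By definition of $\eta_x$,
$$K(z,dv)\ge e^{-A|z-x|^2-\eta_x(v,y)}K(x,dv).$$
The measure $K(x,\cdot)$ is the conditional law of $X_\tau$ given $Y_{[0,\tau]}=y$ under $P^x$. By Jensen's inequality, (8) holds whenever $\xi$ is at least
$$\xi'=\int K(x,dv)\big(\eta_x(v,y)+2A|v-\varphi x|^2\big)+2A|x'-\varphi x|^2.$$
By (4), Lemma 5(c) and conditional Jensen, $E^xe^{c\xi'}\le C$.

**Upper bound.** Given $z$, choose $w\in\mathcal N$ with $|z-w|\le1$. Applying (3) to $x,w$ gives a constant $C_1$ with
$$|v-x'|^2\le\tfrac18|z-x|^2+C_1\big(|v-\varphi w|^2+|x'-\varphi x|^2+\delta(x,w)^2+1\big).$$
Also $q_z\le e^{A+\bar\eta_w}q_w$ and $\eta_z\le\bar\eta_w$. The left side of (7) is therefore at most
$$C\exp\big(\tfrac a8|z-x|^2+aC_1|x'-\varphi x|^2\big)J_w,$$
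where
$$J_w=e^{aC_1\delta(x,w)^2}\frac{p_w}{p_x}V_w,\qquad V_w=\frac1{p_w}\int q_w\,e^{2\bar\eta_w+aC_1|v-\varphi w|^2}\,\mathsf m(dv).$$
The function $V_w$ is a conditional expectation under $P^w$. For small $a$, Jensen, Cauchy–Schwarz, (4) and Lemma 5(c) give $E^wV_w^2\le C$. By Hölder's inequality with exponents $4,2,4$ and Lemma 6,
$$E^xJ_w^{1/2}=e^{aC_1\delta(x,w)^2/2}\int(p_wV_w^2)^{1/4}(p_wp_x)^{1/4}p_x^{1/4}\,d\mathsf w\le Ce^{(aC_1-c)\delta(x,w)^2/2}.$$
Fix $a$ small enough that the right side is at most $C$. Then $J=\sup_{w\in\mathcal N}J_we^{-a|w-x|^2/8}$ satisfies
$$E^xJ^{1/2}\le C\sum_{w\in\mathcal N}e^{-a|w-x|^2/16}\le C.$$
Since $|w-x|^2\le2|z-x|^2+2$, (7) holds whenever $\xi$ is at least $\xi''=C+aC_1|x'-\varphi x|^2+\log^+J$. Take $\xi=1+\xi'+\xi''$. ∎

## 3. Localization of the posterior

Let the data follow (2). The case $u=0$ is $\mathbb P=P^x$. Put
$$x_k=X_{k\tau},\qquad y_k=(Y_{(k-1)\tau+s}-Y_{(k-1)\tau})_{s\le\tau}.$$
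Fix a horizon $n\geq1$. By Bayes' formula, the posterior law of the states at times $0,\tau,\dots,n\tau$, computed from (1) with prior $\mu$, is
$$\Pi^\mu(dz_0\cdots dz_n)\ \propto\ \mu(dz_0)\prod_{k=1}^nq_{z_{k-1}}(z_k,y_k)\,\mathsf m(dz_k). \tag{9}$$
Its last marginal is $\pi^\mu_{n\tau}$. We write $\Pi^\mu[\cdot]$ for integration over $z_0,\dots,z_n$ with the data held fixed.

Assume (3). Let $K_k$ and $\xi_k$ be the objects of Lemma 7 for $(x,x',y)=(x_{k-1},x_k,y_k)$. Then $\Pi^\mu\propto\mu(dz_0)\prod_kK_k(z_{k-1},dz_k)$.

Let $\mathcal F_k$ be the underlying filtration at time $k\tau$, and let $\Lambda_k$ be the Girsanov density that removes $u$ on the $k$-th block. Conditional Cauchy–Schwarz gives, for small $c$,
$$\mathbb E[e^{c\xi_k}\mid\mathcal F_{k-1}]\le\mathbb E[\Lambda_ke^{2c\xi_k}\mid\mathcal F_{k-1}]^{1/2}\,\mathbb E[\Lambda_k^{-1}\mid\mathcal F_{k-1}]^{1/2}\le C. \tag{10}$$
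The first factor is bounded by Lemma 7, and the second by $e^{\beta^2\tau/2}$.

Define the error of a posterior path and its remaining energy by
$$e_k=z_k-x_k,\qquad\mathcal E_k=\sum_{j=k+1}^n\big(|e_j|^2+\eta_{z_{j-1}}(z_j,y_j)\big).$$

**Proposition 8.** *There are constants $\gamma>0$ and $\rho\in(0,1)$ such that a.s., for all $z$ and $0\le k<n$,*
$$\log\Pi^z[e^{\gamma\mathcal E_k}]\le C\rho^k|z-x_0|^2+\sum_{i=1}^n\rho^{(k+1-i)_+}\xi_i. \tag{11}$$
*In particular, with $\zeta_n=\sum_{i=1}^n\rho^{n-i}\xi_i\ge1$,*
$$\log\int e^{\gamma|v-x_n|^2}\pi^z_{n\tau}(dv)\le C\rho^n|z-x_0|^2+\zeta_n. \tag{12}$$
*Each moment of $\zeta_n$ is bounded uniformly in $n$.*

*Proof.* Put $\gamma=a/2$ and $\Xi_k=\sum_{j=k+1}^n\xi_j$. Integrating out $z_n,\dots,z_{k+1}$ in turn with (7) gives
$$\int\prod_{j>k}K_j(z_{j-1},dz_j)\,\exp\Big(a\mathcal E_k-\frac a2\sum_{j=k}^{n-1}|e_j|^2\Big)\le e^{\Xi_k}.$$
The exponent on the left is at least $\gamma\mathcal E_k-\gamma|e_k|^2$. Iterating (8) gives
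$$\int\prod_{j>k}K_j(z_{j-1},dz_j)\ge e^{-A|e_k|^2-\Xi_k}.$$
These bounds also show that (9) is well defined for all point masses simultaneously. Divide the first by the second, and put $M=1+A/\gamma$ and $U_k=\mathcal E_k-M|e_k|^2$. We obtain
$$\Pi^z[e^{\gamma U_k}\mid z_0,\dots,z_k]\le e^{2\Xi_k}.$$
Now halve $\gamma$, keeping $M$ and $U_k$ unchanged. Jensen's inequality gives
$$\Pi^z[e^{\gamma U_k}]\le e^{\Xi_k}. \tag{13}$$

For $k\ge1$ we have $|e_k|^2\le\mathcal E_{k-1}-\mathcal E_k$. Hence $\mathcal E_k\le M(\mathcal E_{k-1}-\mathcal E_k)+U_k$. With $\rho=M/(M+1)$, this reads
$$\mathcal E_k\le\rho\,\mathcal E_{k-1}+(1-\rho)U_k.$$
Since $\mathcal E_0=M|e_0|^2+U_0$, iteration gives
$$\mathcal E_k\le M\rho^k|e_0|^2+\rho^kU_0+(1-\rho)\sum_{j=1}^k\rho^{k-j}U_j.$$
The coefficients of $U_0,\dots,U_k$ sum to one. Those with index less than $i$ sum to $\rho^{(k+1-i)_+}$. Hölder's inequality and (13) now give (11).

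Taking $k=n-1$ gives (12). The moment bound follows from (10) and Minkowski's inequality. ∎

## 4. Forgetting

For two paths $(z_k)$ and $(z'_k)$, put
$$s_k=2A|z_{k-1}-z'_{k-1}|^2+\eta_{z_{k-1}}(z_k,y_k)+\eta_{z'_{k-1}}(z'_k,y_k).$$

**Lemma 9.** *Whenever the normalizing constants in (9) are finite,*
$$\|\pi^\mu_{n\tau}-\pi^\nu_{n\tau}\|\le2\,(\Pi^\mu\otimes\Pi^\nu)\Big[\prod_{k=1}^n(1-e^{-s_k})\Big].$$

*Proof.* Let $\alpha_0=\mu$ and $\alpha_k(dv)=\int\alpha_{k-1}(dz)\,q_z(v,y_k)\,\mathsf m(dv)$. Define $\alpha'_k$ in the same way from $\nu$.

The signed measure $D_k=\alpha_k\otimes\alpha'_k-\alpha'_k\otimes\alpha_k$ changes sign when the coordinates are exchanged. So its negative part is the mirror image of its positive part $D_k^+$. Suppressing $y_k$, it follows that $D_k$ has density
$$\int D^+_{k-1}(dz,dz')\big[q_z(v)q_{z'}(v')-q_{z'}(v)q_z(v')\big]$$
with respect to $\mathsf m\otimes\mathsf m$. By definition of $\eta$, the bracket is at most $q_z(v)q_{z'}(v')(1-e^{-s_k})$, which is nonnegative.

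Induction from $D_0^+\le\mu\otimes\nu$ gives
$$D_n^+(\mathbb R^{2d})\le\|\alpha_n\|\|\alpha'_n\|\,(\Pi^\mu\otimes\Pi^\nu)\Big[\prod_k(1-e^{-s_k})\Big].$$
Finally, $\pi^\mu_{n\tau}(S)-\pi^\nu_{n\tau}(S)=D_n(S\times\mathbb R^d)/(\|\alpha_n\|\|\alpha'_n\|)$ for every Borel set $S$. ∎

Write $\|\alpha\|_{p,x}=\int(1+|v-x|^p)\,|\alpha|(dv)$. For $p\ge1$ and any $x$, we have $\mathcal W_p(\mu,\nu)^p\le2^{p-1}\|\mu-\nu\|_{p,x}$ [Vi, Theorem 6.15].

**Proposition 10.** *Assume (3). For each $p>0$ and $n\ge2$ there is a random variable $\Theta_n$ with $\mathbb E\Theta_n^2\le Ce^{-cn}$ such that a.s., for all $z,z'$,*
$$\|\pi^z_{n\tau}-\pi^{z'}_{n\tau}\|_{p,x_n}\le\Theta_n\big(1+|z-x_0|^p+|z'-x_0|^p\big). \tag{14}$$

*Proof.* By (10), there is a constant $L_0$ such that the event $G=\{\sum_{i\le n}\xi_i\le L_0n\}$ has $\mathbb P(G^c)\le e^{-n}$.

First suppose that $G$ occurs and that $z,z'$ lie within distance $\rho^{-n/4}$ of $x_0$. Put $j=\lfloor n/2\rfloor-1$ and $L_1=(L_0+1)/\gamma$. By (11) and Markov's inequality, $\Pi^z(\mathcal E_j>L_1n)\le Ce^{-n}$. The same holds for the energy $\mathcal E'_j$ of the second path.

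If both energies are at most $L_1n$, then
$$\sum_{k=j+2}^ns_k\le4A(\mathcal E_j+\mathcal E'_j)\le8AL_1n.$$
This sum has at least $n/2$ terms. By convexity of $s\mapsto e^{-s}$,
$$\prod_{k=1}^n(1-e^{-s_k})\le\exp\Big(-\sum_{k=j+2}^ne^{-s_k}\Big)\le\exp\Big(-\frac n2e^{-16AL_1}\Big).$$
Lemma 9 gives $\|\pi^z_{n\tau}-\pi^{z'}_{n\tau}\|\le Ce^{-cn}$ in this case.

Now let $z,z'$ be arbitrary. Write $\alpha=\pi^z_{n\tau}-\pi^{z'}_{n\tau}$, and let $D$ be the bracket in (14). If either point lies outside the ball above, then $\rho^{np/4}D\ge1$. In all cases, therefore,
$$\|\alpha\|^{1/2}\le C\big(e^{-cn}+\mathbf 1_{G^c}+\rho^{np/4}D\big).$$
The bound (12) controls the moments of order $2p$ of both filters about $x_n$. With Cauchy–Schwarz it gives
$$\|\alpha\|_{p,x_n}\le C\|\alpha\|^{1/2}\big(\zeta_n^{p/2}+\rho^{np/2}D\big).$$
Use the preceding bound on $\|\alpha\|^{1/2}$ for the first term, and $\|\alpha\|\le2$ for the second. This proves (14) with $\Theta_n=C\zeta_n^{p/2}(e^{-cn}+\mathbf 1_{G^c})$. The bound on $\mathbb E\Theta_n^2$ follows by Cauchy–Schwarz. ∎

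Let $\pi^v_{k,n}$ be the filter at time $n\tau$ started from the point $v$ at time $k\tau$. It is the conditional law of $z_n$ given $z_k=v$ under (9). Propositions 8 and 10 use the data only through (7), (8) and (10). They therefore apply to $\pi^v_{k,n}$, with $x_k$ as the true initial state and $n-k$ as the number of blocks.

## 5. Proofs of Theorems 1 and 3

Every $t\ge3t_0$ equals $n\tau$ with $n=\lfloor t/t_0\rfloor\ge3$ and $\tau\in[t_0,2t_0]$. All constants are uniform in $\tau$, so estimates at times $n\tau$ cover every such $t$.

### Proof of Theorem 1

**(a) ⇒ (c).** Apply Jensen's inequality to (12) and take expectations.

**(a) ⇒ (b).** For $|x-z|\ge1$, use (14) with $p=1$.

Suppose $0<|x-z|\le1$. Put
$$R=\frac{q_z(z_1,y_1)}{q_x(z_1,y_1)},\qquad\tilde R=\frac R{\Pi^x[R]}.$$
On the coordinates $z_1,\dots,z_n$ we have $\Pi^z=\tilde R\,\Pi^x$. Since $\Pi^x[\tilde R-1]=0$,
$$\pi^z_{n\tau}-\pi^x_{n\tau}=\Pi^x\big[(\tilde R-1)(\pi^{z_1}_{1,n}-\pi^{x_1}_{1,n})\big].$$
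Proposition 10, started at time $\tau$, gives a variable $\Theta$ with $E^x\Theta^2\le Ce^{-cn}$ and
$$\|\pi^z_{n\tau}-\pi^x_{n\tau}\|_{1,x_n}\le\Theta\;\Pi^x\big[|\tilde R-1|(1+|z_1-x_1|)\big]. \tag{15}$$

Take $L^r$ norms under the joint law in which the data follow $P^x$ and the path $(z_k)$ is then drawn from $\Pi^x$. Under this law $(z_1,y_1)\sim Q^x$. By (4), $\|z_1-x_1\|_{L^4}\le C$.

Apply (5) with $s=\pm16$ and with $s=\pm|z-x|^{-1}$. This gives $\|R^{\pm1}\|_{L^{16}}\le C$ and $\|\log R\|_{L^{16}}\le C|z-x|$. Since $|R-1|\le(1+R)|\log R|$, we get $\|R-1\|_{L^8}\le C|z-x|$. Using $1/\Pi^x[R]\le\Pi^x[R^{-1}]$,
$$\|\tilde R-1\|_{L^4}\le2\|R-1\|_{L^8}\|R^{-1}\|_{L^8}\le C|z-x|.$$
Hölder's inequality in (15), with exponents $2,4,4$, proves (b).

**(b) ⇒ (d) and (c) ⇒ (d).** Take $T$ large. In the first case use $|\hat X^x_T-\hat X^z_T|\le\mathcal W_1(\pi^x_T,\pi^z_T)$. In the second, use the triangle inequality through $X_T$.

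**(d) ⇒ (a).** Here constants may depend on $T$. By (4) on $[0,T]$ and conditional Jensen,
$$E^ze^{c|\hat X^z_T-\varphi_Tz|^2}\le C\qquad\text{for all }z. \tag{16}$$
Drive two signals $X^x,X^z$, started at $x$ and $z$, by the same $W$. Given $W$, their observation laws are shifts of Wiener measure. Convexity of relative entropy and (4) give
$$\mathrm{KL}\big(P^x|_{\mathcal Y_T}\,\big\|\,P^z|_{\mathcal Y_T}\big)\le\tfrac12E\int_0^T|h(X^x_s)-h(X^z_s)|^2ds\le\delta_T(x,z)^2+C.$$
The inequality $E_Pf\le\mathrm{KL}(P\|Q)+\log E_Qe^f$ and (16) now give
$$E^x|\hat X^z_T-\varphi_Tz|^2\le C\big(\delta_T(x,z)^2+1\big).$$
Therefore
$$\begin{aligned}|\varphi_Tx-\varphi_Tz|&\le E^x|\varphi_Tx-\hat X^x_T|+E^x|\hat X^x_T-\hat X^z_T|+E^x|\hat X^z_T-\varphi_Tz|\\&\le\theta|x-z|+C\delta_T(x,z)+C.\end{aligned}$$
This is (D). ∎

### Proof of Theorem 3

By (9), $\pi^\nu_{n\tau}$ is a mixture of the measures $\pi^z_{n\tau}$ over $z$ in the support of $\nu$. Part 1 thus follows from (12) and from (14) with $p=1$.

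For part 2, the joint laws of $(X,Y)$ on $[0,t]$ under the two models, started from the same point, differ by at most $\varepsilon\sqrt t$ in total variation. This follows from Girsanov's theorem and Pinsker's inequality. The mean distance between two conditional laws is at most twice the distance between the joint laws. Hence
$$\mathbb E\|\pi^x_t-\tilde\pi^x_t\|\le2\varepsilon\sqrt t. \tag{17}$$
Let $j=\lceil C_2\log(1/\varepsilon)\rceil\ge2$, with $C_2$ large. For $t\le(j+1)t_0$, (17) is enough.

Otherwise write $t=n\tau$ as above, and put $k=n-j\ge1$. We have $\pi^x_t=\Pi^x[\pi^{z_k}_{k,n}]$. By (11),
$$\mathbb E\,\Pi^x[|e_k|^2]\le\mathbb E\,\Pi^x[\mathcal E_{k-1}]\le C(j+1).$$
Proposition 10, started at time $k\tau$, and Cauchy–Schwarz give $\mathbb E\|\pi^x_t-\pi^{x_k}_{k,n}\|\le Ce^{-cj}$.

The true model is a bounded Lipschitz perturbation of (1). It satisfies (3) with the same $t_0$ and a larger $C_0$ that does not depend on $\varepsilon$. So the same bound holds for $\tilde\pi$. Applying (17) from time $k\tau$ gives
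$$\mathbb E\|\pi^x_t-\tilde\pi^x_t\|\le Ce^{-cj}+C\varepsilon\sqrt j.$$
Choose $C_2\ge1/c$. ∎

## 6. Arbitrary priors and almost sure convergence

### 6.1 Passing to continuous time

Fix $s\ge0$. Let $\alpha$ be a finite measure and $\Phi\ge0$ a functional of a signal path. Both may depend on $\mathcal Y_s$. For $t\ge s$ put
$$Z_t(\alpha,\Phi)=\int\alpha(dz)\,\tilde E^z\Big[\Phi(\tilde X)\exp\Big(\int_s^th(\tilde X_{r-s})\cdot dY_r-\tfrac12\int_s^t|h(\tilde X_{r-s})|^2dr\Big)\Big],$$
where $\tilde E^z$ averages over an independent signal started at $z$. The Kallianpur–Striebel formula says that
$$\pi^\mu_t(f)=\frac{Z_t(\pi^\mu_s,f(\tilde X_{t-s}))}{Z_t(\pi^\mu_s,1)}.$$

Condition on $\mathcal Y_s$. If the later increments of $Y$ have Wiener law, then $Z_t(\alpha,\Phi)$ is a martingale, provided its initial value is finite. The density of these increments under $P^\mu$ is $Z_t(\pi^\mu_s,1)$. Consequently
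$$M_t=\frac{Z_t(|\pi^\mu_s-\pi^\nu_s|,\Phi)}{Z_t(\pi^\mu_s,1)},\qquad M'_t=\frac{Z_t(\pi^\nu_s,\Phi)}{Z_t(\pi^\nu_s,1)}$$
are nonnegative martingales under $P^\mu$ and $P^\nu$ respectively, given $\mathcal Y_s$.

Suppose $\Phi\ge1$ and $0\le V(\tilde X_{t-s})\le\Phi(\tilde X)$. Subtracting the two Kallianpur–Striebel ratios, for test functions with $|f|\le V$, gives
$$\int V\,d|\pi^\mu_t-\pi^\nu_t|\le M_t(1+M'_t). \tag{18}$$
It suffices to use such bounds at rational $t$, since the filters are right-continuous and the distances considered are weakly lower semicontinuous.

With $\Phi=V=1$, the maximal inequality gives
$$P^\mu\Big(\sup_{t\ge s}\|\pi^\mu_t-\pi^\nu_t\|>\varepsilon\Big)\le\frac2\varepsilon\,E^\mu\|\pi^\mu_s-\pi^\nu_s\|. \tag{19}$$

### 6.2 Proof of Theorem 4

Take $\tau=t_0=1$. Replace $t_j$ by $k_j=\lceil t_j\rceil$ and $\hat x_j$ by $\varphi_{k_j-t_j}\hat x_j$. By (4), the errors remain tight. Pass to a subsequence so that $1\le k_1<k_2<\cdots$. By Lemma 5(a), the errors are tight under each $P^\mu$.

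Let $Y$ follow $P^\mu$. Given $Y$, draw $(z_k)$ from $\Pi^\mu$ and $(z'_k)$ from $\Pi^\nu$ independently. For $k_j<n$ put
$$H_j=|z_{k_j}-\hat x_j|^2+\eta_{z_{k_j}}(z_{k_j+1},y_{k_j+1}),$$
and define $H'_j$ in the same way from $(z'_k)$.

Up to time $n$, the pair $((z_k),Y)$ has the law of the sampled signal and the observation under $P^\mu$. By the hypothesis and Lemma 5(c), the variables $H_j$ are tight uniformly in $j$ and $n$. The same holds for $H'_j$ if $Y$ follows $P^\nu$. It then also holds when $Y$ follows $P^\mu$, because $P^\mu\ll P^\nu$ on $\sigma(Y)$.

Fix $\varepsilon>0$. Since $s_{k_j+1}\le4A(H_j+H'_j)$, there is $L$ such that each event $\{s_{k_j+1}>L\}$ has probability at most $\varepsilon$. Let $n>k_J$. By Markov's inequality, with probability at least $1-2\varepsilon$, at least half of the indices $j\le J$ have $s_{k_j+1}\le L$. Lemma 9 gives
$$E^\mu\|\pi^\mu_n-\pi^\nu_n\|\le4\varepsilon+2(1-e^{-L})^{J/2}.$$
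Let $n\to\infty$, then $J\to\infty$, then $\varepsilon\to0$. This shows $E^\mu\|\pi^\mu_n-\pi^\nu_n\|\to0$, and (19) gives almost sure convergence. ∎

### 6.3 Proof of Theorem 2

**Part 1** follows from Theorem 1(c) and Theorem 4.

**Part 2.** Fix $\tau=t_0$ and work under $P^0$. By (9),
$$\pi^\nu_{n\tau}=\int\pi^z_{n\tau}\,\nu_n(dz),\qquad\nu_n=P^\nu(X_0\in\cdot\mid\mathcal Y_{n\tau}).$$
The sequence $\nu_n(|z|^p)$ is a nonnegative $P^\nu$-martingale, so it is a.s. bounded. By Lemma 5(a), this also holds under $P^0$. The same applies to $\mu$.

By Borel–Cantelli, $\Theta_n=O(e^{-cn})$ and $\zeta_n=O(n)$ a.s. Put $\hat x_n=\hat X^0_{n\tau}$. By (12), $|\hat x_n-x_n|^2=O(n)$. Integrate (14), and the moment bound implied by (12), against $\mu_n$ and $\nu_n$. After decreasing $c$, we obtain a.s.
$$\|\pi^\mu_{n\tau}-\pi^\nu_{n\tau}\|_{p,\hat x_n}=O(e^{-cn}),\qquad\|\pi^\nu_{n\tau}\|_{p,\hat x_n}=O(n^{p/2}). \tag{20}$$

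Apply Section 6.1 with $s=n\tau$ and $\Phi=1+\sup_{r\le\tau}|\tilde X_r-\varphi_r\hat x_n|^p$. By (4), $\tilde E^z\Phi\le C(1+|z-\hat x_n|^p)$. So $M_s$ and $M'_s$ are bounded by constant multiples of the two quantities in (20).

By the conditional maximal inequality, $\sup_{t\ge s}M_t>n^2M_s$ has $P^\mu$-probability at most $n^{-2}$. The corresponding event for $M'$ has $P^\nu$-probability at most $n^{-2}$. By Borel–Cantelli and Lemma 5(a), almost surely only finitely many of these events occur. Then (18) gives, uniformly over rational $t\in[n\tau,(n+1)\tau]$,
$$\|\pi^\mu_t-\pi^\nu_t\|_{p,\,\varphi_{t-n\tau}\hat x_n}=O(n^{4+p/2}e^{-cn}).$$
This bounds total variation and, for $p\geq1$, a constant multiple of $\mathcal W_p^p$. The constant $c$ depends only on the model and $p$.

**Part 3.** Let $f=(d\mu/d\nu)(X_0)$. By Bayes' formula and Jensen's inequality,
$$\frac{d\pi^\mu_t}{d\pi^\nu_t}(X_t)=\frac{E^\nu[f\mid X_t,\mathcal Y_t]}{E^\nu[f\mid\mathcal Y_t]},\qquad\Big\|\frac{d\pi^\mu_t}{d\pi^\nu_t}\Big\|_{L^{r'}(\pi^\nu_t)}\le\frac{E^\nu[f^{r'}\mid\mathcal Y_t]^{1/r'}}{E^\nu[f\mid\mathcal Y_t]}.$$
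Both martingales on the right converge a.s. The denominator converges to $dP^\mu/dP^\nu$ on $\sigma(Y)$, which is positive by Lemma 5(a). Hence $d\pi^\mu_t/d\pi^\nu_t-1$ stays bounded in $L^{r'}(\pi^\nu_t)$ as $t\to\infty$. By part 2 it decays exponentially in $L^1(\pi^\nu_t)$. Interpolation between these two norms finishes the proof. ∎
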